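\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\title[Non-positively Curved Orbifolds]{Betti Numbers and Homotopy Type of Non-positively Curved Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Gromov's linear bound on Betti numbers, over every field, for finite-volume analytic orbifolds of non-positive curvature without Euclidean factor. This covers locally symmetric orbifolds of non-compact type in every rank, and gives the extension anticipated by Kapon and Slutsky, who treated negative curvature. In both settings we prove more: the universal cover is equivariantly homotopy equivalent to a complex in which the number of orbits of cells is at most linear in the volume. Linear bounds on presentations and on the group homology of lattices with torsion follow.
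\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a Hadamard manifold of dimension $n\ge 2$ whose sectional curvature satisfies $-1\le K\le 0$, and $\Gamma\le\Isom(X)$ is a lattice, that is, a discrete subgroup with $\Vol(X/\Gamma)<\infty$. We allow torsion, so $X/\Gamma$ is an orbifold. By its homology we mean that of the underlying space. The main examples come from lattices in semisimple Lie groups, acting on symmetric spaces of non-compact type. These spaces are real analytic, but they are negatively curved only in rank one.

For manifolds, the basic relation between volume and topology is due to Gromov \cite[\S\S10--13]{BGS85}.

\begin{thm}[Gromov]\label{thm:gromov}
Suppose that $X$ is real analytic without Euclidean de Rham factor, or that $K<0$. If $\Gamma$ is torsion-free, then for every field $\F$,
\[
\sum_i b_i(X/\Gamma;\F)\le C_n\Vol(X/\Gamma),
\]
where $C_n$ depends only on $n$.
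\end{thm}

For orbifolds, it is the negatively curved half of this theorem that has been established. Samet \cite{Sa} proved it in characteristic $0$. Senska \cite{Se} treated hyperbolic orbifolds over all fields, with a constant depending on the orders of the finite subgroups of $\Gamma$. Kapon and Slutsky \cite{KS} then proved it for $K<0$ over all fields, with a constant depending only on $n$, and suggested that their theorem should extend to non-positive curvature.

We carry out this extension under Gromov's hypotheses, and we bound the equivariant homotopy type itself.

\begin{thm}\label{thm:main}
For each $n$ there is a constant $C_n$ with the following property. Suppose that $X$ is real analytic without Euclidean de Rham factor, or that $K<0$, and let $\Gamma$ be any lattice. Then $X$ is $\Gamma$--homotopy equivalent to a $\Gamma$--CW complex with finite stabilizers and at most $C_n\Vol(X/\Gamma)$ orbits of cells.

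In particular, $X/\Gamma$ is homotopy equivalent to a CW complex with at most $C_n\Vol(X/\Gamma)$ cells, and for every field $\F$,
\[
\sum_i b_i(X/\Gamma;\F)\le C_n\Vol(X/\Gamma).
\]
\end{thm}

The lattice need not be cocompact, irreducible or virtually torsion-free, and nothing is assumed about the orders of its finite subgroups. In positive characteristic, the homology of the group $\Gamma$ differs from that of $X/\Gamma$ and can be non-zero in infinitely many degrees. Since Theorem~\ref{thm:main} is equivariant, it controls this homology too.

\begin{cor}\label{cor:group}
Under the same hypotheses, there is a $K(\Gamma,1)$ with at most $C_n(j+1)^{n-1}\Vol(X/\Gamma)$ cells in each dimension $j$. Hence, after enlarging $C_n$, the group $\Gamma$ has a presentation with at most $C_n\Vol(X/\Gamma)$ generators and relations, and
\[
\dim_\F H_j(\Gamma;V)\le C_n(j+1)^{n-1}\dim_\F V\cdot\Vol(X/\Gamma)
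\]
for every field $\F$ and every finite-dimensional $\F[\Gamma]$--module $V$.
\end{cor}

Models of linear size, even simplicial ones, were known for arithmetic locally symmetric \emph{manifolds}, by work of Gelander \cite{Ge04} and Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR}. Bader--Gelander--Sauer \cite{BGS20} constructed such models for thick parts of pinched negatively curved manifolds. For irreducible lattices with torsion in semisimple groups, Gelander \cite{Ge11} bounded the number of generators linearly, and Slutsky \cite{Sl} made this bound sublinear along Benjamini--Schramm convergent sequences in higher rank. In another direction, Qian \cite{Qi} recently proved the Betti number bound for manifolds whose universal cover contains no flat plane. That result concerns torsion-free groups and excludes higher rank; it neither contains ours nor is contained in it.

Our topological input is a cellular and equivariant form of the bound of Kapon and Slutsky on the Betti numbers of spherical quotients \cite[Thm.~1.3]{KS}. As in their proof, the starting point is Jordan's theorem. Unlike theirs, our constant is not explicit.

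\begin{thm}\label{thm:finite}
Let $O(d)$ act smoothly on a closed manifold $V$. There is a constant $C$, depending only on this action, such that for every finite subgroup $G\le O(d)$, the manifold $V$ is $G$--homotopy equivalent to a $G$--CW complex with at most $C$ orbits of cells.
\end{thm}

To deduce Theorem~\ref{thm:main}, we stratify $X$ by the minimal sets of short stable isometries, split off the collapsed Euclidean factor of each stratum, and count thick points of strata by pushing them along normal rays into larger strata. These ideas are Gromov's \cite{BGS85}, and Samet \cite{Sa} adapted them to elliptic elements. Two further steps are needed. First, when torsion and flats occur together, bounded powers of short isometries need not commute. Lemma~\ref{lem:stable} shows that they nevertheless preserve minimal sets. Second, we replace good covers by Morse theory for a minimum of convex functions, in the spirit of \cite{GR,Ar}. Convexity lets us count the critical points and describe them with no transversality assumption.

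\subsection{Sharpness}
The hypotheses of Theorem~\ref{thm:main} cannot simply be omitted, even for manifolds. The product of a closed hyperbolic surface with a short circle is analytic and has arbitrarily small volume. Gromov constructed a smooth finite-volume $3$--manifold with $-1\le K\le0$, no Euclidean factor and $b_1=\infty$; see \cite[\S5.1]{Gr} and \cite[\S11.1]{BGS85}.

The linear dependence on the volume is optimal in every dimension. Indeed, some hyperbolic $n$--manifold groups surject onto non-abelian free groups \cite{Lu}, so $b_1$ grows linearly along suitable covers. Cells cannot be replaced by simplices in this generality, since hyperbolic Dehn fillings of the figure-eight knot complement have bounded volume and unbounded torsion in $H_1$.

The exponent $n-1$ in Corollary~\ref{cor:group} is optimal as well. The hyperbolic lattice $\Gamma=O^+(n,1;\Z)$ contains the diagonal group $\{\pm1\}^n$. The equivariant Stiefel--Whitney classes of the tangent bundle of $\mathbb H^n$ restrict on this subgroup to the elementary symmetric polynomials. So $H^*(\Gamma;\F_2)$ contains a polynomial ring with generators in degrees $1,\dots,n$, and $\dim H^j(\Gamma;\F_2)$ is at least a constant multiple of $j^{n-1}$.

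\section{Cell structures for actions of finite linear groups}

From now on $C$ denotes a constant, possibly changing from line to line, which depends only on $n$ unless we say otherwise.

\subsection{Counting equivariant cells}
In this section $\Gamma$ is an arbitrary discrete group. An \emph{equivariant cell} is a space $\Gamma/H\times D^j$ with $H$ finite. For $\Gamma$--spaces $A\subset B$, let $c_\Gamma(B,A)$ be the least $r$ such that the inclusion extends to a $\Gamma$--homotopy equivalence $A'\to B$, where $A'$ is obtained from $A$ by attaching $r$ equivariant cells one after another, in any order of dimensions. We put $c_\Gamma(B,A)=\infty$ if there is no such $r$, and write $c_\Gamma(B)=c_\Gamma(B,\emptyset)$. If $c_\Gamma(B)$ is finite, then by cellular approximation $B$ is $\Gamma$--homotopy equivalent to a $\Gamma$--CW complex with $c_\Gamma(B)$ orbits of cells.

The following rules are obtained by transporting attaching maps along homotopy equivalences and applying the gluing lemma.
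\begin{enumerate}[label=(C\arabic*)]
\item A map of pairs which is a $\Gamma$--homotopy equivalence on both members preserves $c_\Gamma$. For $A\subset B\subset B'$ we have $c_\Gamma(B',A)\le c_\Gamma(B',B)+c_\Gamma(B,A)$.
\item If $B$ is a homotopy pushout of $A\leftarrow A_0\hookrightarrow B_0$, then $c_\Gamma(B,A)\le c_\Gamma(B_0,A_0)$. This applies when $B_0$ is attached to $A$ along a cofibration $A_0\subset B_0$. It also applies when $B$ has an invariant metric and is the union of invariant open sets $A$ and $B_0$ with intersection $A_0$.
\item The number $c_\Gamma$ is subadditive under disjoint unions. It does not increase under induction $\Gamma\times_H(-)$ from a subgroup, or when a cofibred pair is multiplied by $(D^j,S^{j-1})$.
\end{enumerate}

\subsection{Flat actions}

\begin{lem}\label{lem:flat}
Let $H$ act properly, cocompactly and isometrically on $\R^d$ or on a flat $d$--torus. Then this space has an $H$--CW structure in which the number of orbits of cells is bounded in terms of $d$.
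\end{lem}

\begin{proof}
In the first case the image of $H$ in $\Isom(\R^d)$ is crystallographic. By Bieberbach's theorems there are finitely many such groups up to affine conjugacy. For each of them, fix an equivariant CW structure with finitely many orbits, such as the barycentric subdivision of a Dirichlet tiling. In the second case, apply the first to the group of all lifts of elements of $H$ to $\R^d$, and divide by the deck group.
\end{proof}

\begin{lem}\label{lem:product}
Let $\Gamma\to\Lambda$ be a surjective homomorphism. Let $\Gamma$ act isometrically on a Euclidean space $E$ of dimension at most $n$, so that the kernel of $\Gamma\to\Lambda$ acts properly and cocompactly. Then $c_\Gamma(\Omega\times E)\le C\,c_\Lambda(\Omega)$ for every $\Lambda$--space $\Omega$.
\end{lem}

\begin{proof}
We may assume that $\Omega$ is built from $c_\Lambda(\Omega)$ equivariant cells. Over a cell $\Lambda/G\times D^j$ lies the piece $(\Gamma\times_HE)\times D^j$, where $H$ is the preimage of $G$. As $G$ is finite, $H$ acts properly and cocompactly on $E$. Apply Lemma~\ref{lem:flat} and (C1)--(C3).
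\end{proof}

\subsection{Reduction to finitely many compact groups}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The closed subgroups of $O(d)$ form a compact space in the Hausdorff metric. Let $\mathcal H$ be the closure of the set of finite subgroups. By Jordan's theorem, each finite subgroup has an abelian subgroup of index bounded in terms of $d$. This property passes to limits, so the identity component $H^0$ of each $H\in\mathcal H$ is a torus. By the theorem of Montgomery and Zippin \cite{MZ}, every closed subgroup sufficiently close to $H$ is conjugate into $H$. By compactness, there is a finite list of groups $H\in\mathcal H$ such that every finite subgroup is conjugate into one of them. It therefore suffices to bound $c_G(V)$ for the finite subgroups $G$ of one fixed $H$.

By Illman's theorem \cite{Il}, $V$ has a finite $H$--CW structure. Fix one, with cells $H/L\times D^j$. Give $H/L$ an $H$--invariant Riemannian metric. Its components are $H^0$--orbits, so it is a union of at most $[H:H^0]$ flat tori. Applying Lemma~\ref{lem:flat} to the stabilizers in $G$ of these tori bounds $c_G(H/L)$ independently of $G$. Now sum over the cells using (C1)--(C3).
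\end{proof}

\subsection{Representations and vector bundles}

\begin{prop}\label{prop:bundle}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $W$ is a real representation of a finite group $G$ and $\dim W\le n$, then $c_G(W,W\setminus 0)\le C$.
\item If $\xi$ is a $\Gamma$--vector bundle of rank at most $n$ over a smooth proper $\Gamma$--manifold $B$, identified with the zero section, then $c_\Gamma(\xi,\xi\setminus B)\le C\,c_\Gamma(B)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Choose an invariant inner product. The disc $D(W)$ is obtained from the sphere $S(W)$ by adding a point and then attaching $S(W)\times D^1$. Hence $c_G(D(W),S(W))\le 1+c_G(S(W))$. Apply Theorem~\ref{thm:finite} to the image of $G$ in $O(W)$.

(b) Equivariant vector bundles over proper $\Gamma$--CW complexes are homotopy invariant \cite[\S1]{LO}, so we may assume that $B$ is built from $c_\Gamma(B)$ equivariant cells. Over $\Gamma/G\times D^j$ the bundle has the form $(\Gamma\times_GW)\times D^j$. Thus the disc bundle is obtained from the sphere bundle by attaching, for each cell, one pair $\Gamma\times_G(D(W),S(W))\times(D^j,S^{j-1})$. Now use (a).
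\end{proof}

\section{The strata of a non-positively curved orbifold}

In this section we decompose $X$ into strata, bound the total size of their thick parts by the volume, and build a small model of each stratum. Proposition~\ref{prop:bundle} then allows us to assemble the models.

\subsection{Displacement and stability}
For an isometry $\gamma$ write
\[
d_\gamma(x)=d(x,\gamma x),\qquad |\gamma|=\inf d_\gamma,\qquad \Min(\gamma)=\{x:d_\gamma(x)=|\gamma|\}.
\]
It is \emph{semisimple} if $\Min(\gamma)\neq\emptyset$ and \emph{parabolic} otherwise. We use the following standard facts freely; see \cite[II.2, II.6]{BH} and \cite[\S\S6--7]{BGS85}.
\begin{itemize}
\item The function $d_\gamma$ is convex, $2$--Lipschitz, and smooth where it is positive.
\item For $j\ge1$, $\gamma^j$ is semisimple if and only if $\gamma$ is, and $\Min(\gamma)\subset\Min(\gamma^j)$.
\item Projection to a non-empty closed convex $\gamma$--invariant set $D$ does not increase $d_\gamma$. So $\gamma|_D$ is semisimple if and only if $\gamma$ is, and $\Min(\gamma|_D)=\Min(\gamma)\cap D$.
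\item The minimal set of a product isometry is the product of the minimal sets. Euclidean isometries are semisimple.
\item Finitely many commuting semisimple isometries have a common point in their minimal sets, and generate a group of semisimple isometries.
\item The union $P(L)$ of the lines parallel to a line $L$ is closed and convex, and splits as $P'\times\R$.
\end{itemize}

Analyticity, or negative curvature, will be used only through the following property.
\begin{enumerate}[label=(P)]
\item If $c_1,c_2:\R\to X$ are unit speed geodesics and $d(c_1(t),c_2(t))$ is constant on a non-trivial interval, then it is constant on $\R$.
\end{enumerate}
If $X$ is analytic, then (P) holds because the squared distance is analytic. If $K<0$, the flat parallelogram spanned by the two segments must be degenerate, so $c_2(t)=c_1(t+a)$ and (P) holds again. We prove Theorem~\ref{thm:main} for every $X$ which satisfies (P) and has no Euclidean factor.

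Property (P) passes to complete totally geodesic submanifolds. It implies that the closed convex set $\Min(\gamma)$ contains the whole line through any two of its points. So $\Min(\gamma)$, if non-empty, is a connected complete totally geodesic submanifold. The same is true of $P(L)$. Indeed, if $L_1,L_2$ are parallel to $L$, let $\sigma_t$ be the geodesic starting at $L_1(t)$ and passing through $L_2(t)$. By (P), $d(\sigma_t(s),\sigma_{t'}(s))=|t-t'|$ for all $s$, so each curve $t\mapsto\sigma_t(s)$ is a line parallel to $L$.

For an integer $q\ge1$, call $\gamma$ \emph{$q$--stable} if it is semisimple and $\Min(\gamma^q)=\Min(\gamma)$. It is then $q'$--stable for each divisor $q'$ of $q$. Comparing dimensions in the increasing chain $\Min(\gamma^{q^i})$, we get:
\begin{equation}\label{eq:power}
\text{if $\gamma$ is semisimple, then $\gamma^{q^i}$ is $q$--stable for some $0\le i\le n$.}
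\end{equation}

\subsection{Margulis groups}
The Margulis lemma \cite[\S8]{BGS85} provides $0<\eps_0\le1$ and $m\in\mathbb N$, depending only on $n$, such that
\[
\Gamma_{\eps_0}(x)=\langle\gamma\in\Gamma: d_\gamma(x)\le\eps_0\rangle
\]
has a nilpotent subgroup of index at most $m$, for every $x\in X$. By Mal'cev's theorem \cite[Thm.~3.6]{We}, there is an integer $J=J(n)$ such that every solvable subgroup of $GL_d(\mathbb C)$, $d\le n$, has a triangularizable normal subgroup of index dividing $J$. A triangularizable group of orthogonal matrices is diagonalizable. So in a solvable subgroup of $O(d)$, all $J$th powers commute. Put
\[
M=m!\,J\,n!.
\]

In this subsection $X$ may be any Hadamard manifold of dimension at most $n$ satisfying (P). A \emph{Margulis group} is a finitely generated discrete subgroup of $\Isom(X)$ with a nilpotent subgroup of index at most $m$. Subgroups of Margulis groups are Margulis groups. We begin with a classical fact; compare \cite[\S7]{BGS85}.

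\begin{lem}\label{lem:nilpotent}
Let a finitely generated torsion-free nilpotent group $N$ act properly and isometrically on a Hadamard manifold. Then its semisimple elements are central. If $N$ contains a parabolic element, so does its centre.
\end{lem}

\begin{proof}
Both statements are trivial for abelian groups, so let $N$ be non-abelian. We prove the first by induction on the nilpotency class. The normal closure $B$ of a semisimple element $\alpha$ lies in $\langle\alpha,[N,N]\rangle$, so it has smaller class. By induction, the conjugates of $\alpha$ are central in $B$. Thus $B$ is free abelian and consists of semisimple elements. By the flat torus theorem, translation length extends to a Euclidean norm on $B\otimes\R$. Conjugation by $N$ preserves this norm and is unipotent, so it is trivial.

For the second statement take a central element $1\ne z\in[N,N]$. It has infinite order, so it is not elliptic. If it were hyperbolic, $N$ would act by translations on the line factor of $\Min(z)$, giving a homomorphism $N\to\R$ which is non-zero on $z$. This is impossible, so $z$ is parabolic.
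\end{proof}

Given a Margulis group $N$, choose a normal nilpotent subgroup $N_0$ of index dividing $m!$. Its torsion subgroup $T$ is finite and normal in $N$, so $F=\Fix(T)$ is a non-empty $N$--invariant complete totally geodesic submanifold. Lemma~\ref{lem:nilpotent} applies to the action of $N_0/T$ on $F$. We use this notation in the next two proofs.

\begin{lem}\label{lem:stable}
Let $N$ be a Margulis group.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha_1,\dots,\alpha_r\in N$ are $M$--stable, then $\bigcap_i\Min(\alpha_i)\ne\emptyset$.
\item If $\alpha\in N$ is $M$--stable, then $\beta^M$ preserves $\Min(\alpha)$ for every $\beta\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The elements $\alpha_i^M$ lie in $N_0$, and their restrictions to $F$ commute by Lemma~\ref{lem:nilpotent}. Hence the sets $\Min(\alpha_i^M)=\Min(\alpha_i)$ have a common point in $F$.

(b) Put $a=\alpha^{m!}$ and $b=\beta^{m!}$, both in $N_0$. Since $a$ is central modulo $T$, the group $B=\langle a\rangle T$ is normalized by $b$.

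If $a$ is elliptic, then $B=T$. In this case put $P'=X$ and choose $o\in F$. If $a$ is hyperbolic, choose an axis $L\subset F$ of $a$. As $a$ and $b$ commute on $F$, the line $bL$ is also an axis of $a$, hence parallel to $L$. So $B$ and $b$ preserve $P(L)=P'\times\R$ and its splitting. In this case let $o\in P'$ be the point corresponding to $L$.

In both cases $P'$ is a Hadamard manifold of dimension at most $n$. Denote the induced isometries of $P'$ by bars. The nilpotent group $\bar B$ fixes $o$, so it embeds in $O(T_oP')$. Hence the group $D$ generated by the $J$th powers in $\bar B$ is abelian. It is normalized by $\bar b$, so it also fixes $\bar bo$.

Parallel transport along $[o,\bar bo]$ identifies the tangent representations of $D$ at the two endpoints. The differential of $\bar b$ identifies them up to the automorphism of $D$ given by conjugation by $\bar b$. Therefore this automorphism permutes the at most $n$ characters occurring in $T_oP'\otimes\mathbb C$. These characters separate the elements of $D$, so $\bar b^{\,n!}$ centralizes $D$.

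It follows that $\bar b^{\,Jn!}$ preserves $\Fix(\bar a^{Jn!})$. The set $\Min(\alpha)=\Min(\alpha^M)$ equals this fixed set in the elliptic case, and its product with $\R$ in the hyperbolic case. So $\beta^M=b^{Jn!}$ preserves it.
\end{proof}

\begin{lem}\label{lem:gradient}
Let $\gamma_1,\dots,\gamma_r$ belong to a Margulis group, each being parabolic or $M$--stable. If $x\notin\bigcup_i\Min(\gamma_i)$, then $0$ is not in the convex hull of the gradients $\nabla d_{\gamma_i}(x)$.
\end{lem}

\begin{proof}
Suppose otherwise. After discarding some $\gamma_i$, the point $x$ minimizes a convex function $\phi=\sum a_id_{\gamma_i}$ with all $a_i>0$. Let $N=\langle\gamma_1,\dots,\gamma_r\rangle$. If all $\gamma_i$ are $M$--stable, Lemma~\ref{lem:stable}(a) gives a point where $\phi$ is smaller. So $N$ contains a parabolic element.

Let $D$ be the closed convex hull of $Nx$. We first find a non-empty closed convex $N$--invariant set $D'\subset D$ which misses $x$. By Lemma~\ref{lem:nilpotent}, the centre of $N_0/T$ contains an element $z_1$ which is parabolic on $F$. Its conjugates $z_1,\dots,z_s$ in $N/T$ are finite in number and commute. The set $D\cap F$ contains the circumcentre of $Tx$, and $\psi=\sum_jd_{z_j}$ is an $N$--invariant convex function on it. The sublevel sets of $d_{z_1}$ in $D\cap F$ are invariant under all $z_j$. Projecting a point to a lower non-empty sublevel set therefore strictly decreases $\psi$. So $\psi$ has no minimum, and a suitable sublevel set of $\psi$ serves as $D'$.

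Let $x'$ be the projection of $x$ to $D'$. Then $d_{\gamma_i}\le d_{\gamma_i}(x)$ on $[x,x']$, with equality because $x$ minimizes $\phi$. By (P), each $d_{\gamma_i}$ is constant on the line $L$ through $x$ and $x'$. Hence $N$ preserves $P(L)=P'\times\R$ and acts on the second factor by translations. In particular $D\subset P(L)$.

Let $t$ be the coordinate on that factor, with $t(x)=0<t(x')$. Since $x'$ is the nearest point of $D'$ to $x$, we have $t\ge t(x')$ on $D'$. As $D'$ is invariant, the translations are all trivial. But then $t$ vanishes on $Nx$, hence on $D$, contradicting $x'\in D$.
\end{proof}

\subsection{Singular submanifolds}
We return to the lattice $\Gamma\le\Isom(X)$. Put
\[
\eps=\frac{\eps_0}{M+n+1},\qquad q=M^{n+1},\qquad
\Delta=\{\gamma\in\Gamma:\gamma\text{ is $q$--stable},\ |\gamma|\le\eps\}.
\]
Let $\cY$ be the family of non-empty intersections of sets $\Min(\gamma)$ with $\gamma\in\Delta$. It contains $X=\Min(1)$ and is $\Gamma$--invariant. It is locally finite because $\Gamma$ acts properly. For $Y\in\cY$, let $\Gamma_Y$ be its setwise stabilizer, and put
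\[
\Delta_Y=\{\gamma\in\Delta:Y\subset\Min(\gamma)\},\qquad A_Y=\langle\Delta_Y\rangle .
\]
Then $Y=\bigcap_{\alpha\in\Delta_Y}\Min(\alpha)$, and $\Delta_Y\subset\Gamma_{\eps_0}(x)$ for all $x\in Y$. By Lemma~\ref{lem:stable}(b),
\begin{equation}\label{eq:preserve}
\beta^M\in\Gamma_Y\qquad\text{for all }x\in Y,\ \beta\in\Gamma_{\eps_0}(x).
\end{equation}

\smallskip\noindent\textbf{The collapsed factor.}
An elliptic element of $\Delta_Y$ fixes $Y$ pointwise. If $\alpha\in\Delta_Y$ is hyperbolic and $x\in Y$, then $\alpha^Mx\in Y$ by \eqref{eq:preserve}, so $Y$ contains the axis of $\alpha$ through $x$. Thus each element of $\Delta_Y$ preserves $Y$ and has constant displacement on it. It is therefore a translation of the Euclidean de Rham factor of $Y$ \cite[II.6.15]{BH}. Let $E_Y$ be the span of these translations, and write
\[
Y=Y'\times E_Y .
\]
The Hadamard manifold $Y'$, possibly a point, satisfies (P) and $-1\le K\le0$. The group $A_Y$ acts trivially on $Y'$. Its orbits in $E_Y$ are $n\eps$--dense, since $E_Y$ is spanned by translations of length at most $\eps$.

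Conjugation by $\Gamma_Y$ permutes $\Delta_Y$, so $\Gamma_Y$ preserves the splitting. Let $\Lambda_Y$ be its image in $\Isom(Y')$. Given $x=(y,e)\in Y$, any lift of $\lambda\in\Lambda_Y$ can be multiplied by an element of $A_Y$ to give a lift $\gamma$ with $d_\gamma(x)\le d_\lambda(y)+n\eps$. Hence $\Lambda_Y$ is discrete, and by the choice of $\eps$,
\begin{equation}\label{eq:margulis}
\{\lambda\in\Lambda_Y:d_\lambda(y)\le(M+1)\eps\}\ \text{ generates a Margulis group.}
\end{equation}

Suppose that $Z\subset Y$ are both in $\cY$. Then $\Delta_Y\subset\Delta_Z$, so the convex set $Z$ is $A_Y$--invariant, and
\begin{equation}\label{eq:split}
Z=\bar Z\times E_Y,\qquad \bar Z=Z'\times E',\qquad E_Z=E'\times E_Y .
\end{equation}
Here $\bar Z\subset Y'$ is complete and totally geodesic, and $E'$ is Euclidean. Let $\rho_Z:Y'\to Z'$ be the nearest point projection to $\bar Z$ followed by the projection to $Z'$. It is $1$--Lipschitz.

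\smallskip\noindent\textbf{The open strata.}
Let $S_Y$ be the set of $\lambda\in\Lambda_Y$ with $|\lambda|\le M\eps$ such that either
\begin{enumerate}[label=(\roman*)]
\item $\lambda$ is parabolic, or
\item $\lambda$ is $M^{\dim Y}$--stable and $\Min(\lambda)\times E_Y\in\cY\setminus\{Y\}$.
\end{enumerate}
This set is invariant under conjugation in $\Lambda_Y$. It is empty if $\dim Y=0$, so its semisimple elements are always $M$--stable. The exponent in (ii) allows us to lose one power of $M$ each time we pass to a smaller submanifold.

\begin{lem}\label{lem:S}
Let $\gamma\in\Delta\setminus\Delta_Y$ with $\Min(\gamma)\cap Y\ne\emptyset$. Then $\gamma^M\in\Gamma_Y$, its image $\lambda$ lies in $S_Y$, and $\Min(\lambda)\times E_Y=\Min(\gamma)\cap Y$.
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:preserve}, and $|\lambda|\le|\gamma^M|\le M\eps$. The set $Z=\Min(\gamma)\cap Y$ belongs to $\cY\setminus\{Y\}$, and equals $\Min(\gamma^{M^i}|_Y)$ for $1\le i\le n+1$. Write $Z=\bar Z\times E_Y$ by \eqref{eq:split}. Projecting to $Y'$ gives $\Min(\lambda^{M^{i-1}})=\bar Z$ for these $i$, as required.
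\end{proof}

Let $Y^\circ$ be the complement in $Y$ of all members of $\cY$ properly contained in $Y$. Each such member lies in $\Min(\gamma)$ for some $\gamma\in\Delta\setminus\Delta_Y$. So Lemma~\ref{lem:S} and condition (ii) give
\begin{equation}\label{eq:stratum}
Y^\circ=\Omega_Y\times E_Y,\qquad\text{where}\quad \Omega_Y=Y'\setminus\bigcup_{\lambda\in S_Y}\Min(\lambda).
\end{equation}

\subsection{The thick parts of the strata}
For $0<\eta\le\eps$ define
\[
Y'_\eta=\{y\in Y': d_\lambda(y)\ge\eta\text{ for all }\lambda\in S_Y\}.
\]
Call a subset of a metric space \emph{separated} if distinct points are at distance greater than $1$. Let $\nu_\eta(Y)$ be the supremum of the cardinalities of separated subsets of $Y'_\eta/\Lambda_Y\subset Y'/\Lambda_Y$. We will bound the sum of these numbers by the volume. Recall that, by volume comparison, packing and covering numbers of balls in $Y'$ are bounded in terms of $n$ and the radii.

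\begin{lem}\label{lem:thick}
There is $k(\eta)$, depending only on $n$ and $\eta$, such that for all $Y\in\cY$ and $y\in Y'_\eta$, at most $k(\eta)$ elements $\lambda\in\Lambda_Y$ satisfy $d_\lambda(y)\le4$.
\end{lem}

\begin{proof}
Put $\delta=\eps/(2q^n)$. Choose $Q=Q(n)$ so that among any $Q+1$ points in a ball of radius $n\eps$ in $\R^n$, two are within distance $\delta$. Put $\theta=\eta/(2MQq^n)$.

Choose a $\theta/4$--dense subset of $\bar B(y,2)$ and a partition of $\bar B(y,6)$ into sets of diameter at most $\theta/2$, both of size bounded in terms of $n$ and $\eta$. Let $k(\eta)$ bound the number of maps from the first to the second. If the lemma fails, two distinct elements are $\theta$--close on $\bar B(y,2)$. This gives $1\ne\lambda\in\Lambda_Y$ with
\[
d_\lambda\le\theta\quad\text{on }\bar B(y,2).
\]

The order of $\lambda$ exceeds $1/\theta$. Indeed, if it is $j\le1/\theta$, then $\lambda$ fixes the circumcentre $o\in\bar B(y,1)$ of the orbit of $y$. Its differential at $o$ moves some unit vector $v$ by at least $2\sin(\pi/j)\ge4/j\ge4\theta$. Since $\exp_o$ does not decrease distances, $d_\lambda(\exp_ov)\ge4\theta$, a contradiction. Also, $\lambda$ is semisimple, since otherwise $\lambda\in S_Y$ and $d_\lambda(y)<\eta$.

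Fix a lift $\gamma_0\in\Gamma_Y$ of $\lambda$ and a point $e\in E_Y$. The orbits of $A_Y$ are $n\eps$--dense, so there are $0\le r<s\le Q$ and $a\in A_Y$ with $d(a\gamma_0^se,\gamma_0^re)\le\delta$. The element $\gamma_1=\gamma_0^{-r}a\gamma_0^s$ lifts $\lambda^{s-r}$. It is therefore semisimple, and
\[
|\gamma_1|\le d_{\gamma_1}(y,e)\le Q\theta+\delta\le\eps/q^n.
\]
By \eqref{eq:power}, $\gamma=\gamma_1^{q^i}$ belongs to $\Delta$ for some $i\le n$. Its image in $\Lambda_Y$ is $\lambda^l$ with $1\le l\le Qq^n<1/\theta$. This image is non-trivial, so $\gamma\notin\Delta_Y$. As $\gamma$ preserves $Y$, its minimal set meets $Y$, and Lemma~\ref{lem:S} gives $\lambda^{lM}\in S_Y$. But $d_{\lambda^{lM}}(y)\le MQq^n\theta<\eta$, contradicting $y\in Y'_\eta$.
\end{proof}

The next lemma moves a thick point to a larger stratum, in a way that lets us recover it.

\begin{lem}\label{lem:push}
Let $Z\in\cY\setminus\{X\}$ and $z\in Z'_\eta$. There are $Y\in\cY$ with $Z\subsetneq Y$, a point $y\in Y'_{\eta/M}$ and an element $\lambda\in\Lambda_Y$ such that
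\[
Z=\Min(\lambda)\times E_Y,\qquad d_\lambda(y)\le1,\qquad\rho_Z(y)=z.
\]
\end{lem}

\begin{proof}
Choose $Y\in\cY$ minimal among those properly containing $Z$, and use the notation of \eqref{eq:split}. Let
\[
R=\{\lambda\in S_Y:\Min(\lambda)=\bar Z\}.
\]
This set is finite by discreteness. For $\gamma\in\Delta_Z\setminus\Delta_Y$, minimality of $Y$ gives $\Min(\gamma)\cap Y=Z$. So $R$ is non-empty by Lemma~\ref{lem:S}.

Let $c$ be a geodesic ray in $Y'$, orthogonal to $\bar Z$, which starts at a point of $\bar Z$ over $z$. For $\lambda\in R$, the convex function $d_\lambda(c(t))-|\lambda|$ vanishes only at $t=0$, so it tends to infinity. Hence there is a point $y$ on $c$ with
\[
\min_{\lambda\in R}\bigl(d_\lambda(y)-|\lambda|\bigr)=\eps .
\]
Let $\lambda$ attain the minimum. Then $d_\lambda(y)\le(M+1)\eps\le1$ and $\rho_Z(y)=z$. It remains to show that $y\in Y'_{\eta/M}$.

Suppose that $\mu\in S_Y$ and $d_\mu(y)<\eta/M$. By \eqref{eq:margulis} and Lemma~\ref{lem:stable}(b), $\mu^M$ preserves $\Min(\lambda)=\bar Z$. Its lifts therefore lie in $\Gamma_Z$, and it acts on $\bar Z=Z'\times E'$ as the product of an element $\mu'\in\Lambda_Z$ and a Euclidean isometry. Since $\rho_Z$ is $1$--Lipschitz and intertwines $\mu^M$ with $\mu'$, we have $d_{\mu'}(z)<\eta$. Thus
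\[
|\mu'|\le M\eps\qquad\text{and}\qquad\mu'\notin S_Z .
\]
In particular $\mu'$ is semisimple, and hence so is $\mu$.

By the definition of $S_Y$, the set $W=\Min(\mu)\times E_Y$ lies in $\cY\setminus\{Y\}$, and
\[
\Min\bigl(\mu^{M^i}|_{\bar Z}\bigr)=\Min(\mu)\cap\bar Z\ne\emptyset\qquad(1\le i\le\dim Y).
\]
So $W\cap Z\in\cY$, and by \eqref{eq:split} we can write $W\cap Z=V\times E_Z$ with $V\subset Z'$. Projecting to $Z'$ gives $\Min\bigl((\mu')^{M^{i-1}}\bigr)=V$ for these $i$. As $\dim Z<\dim Y$, the element $\mu'$ is $M^{\dim Z}$--stable. Now $\mu'\notin S_Z$ forces $W\cap Z=Z$. Thus $Z\subset W\subsetneq Y$, and minimality of $Y$ gives $W=Z$. But then $\mu\in R$, so $d_\mu(y)\ge\eps$, a contradiction.
\end{proof}

\begin{prop}\label{prop:count}
For $0<\eta\le\eps$,
\[
\sum_{Y\in\cY/\Gamma}\nu_\eta(Y)\le C(n,\eta)\Vol(X/\Gamma).
\]
In particular, each $Y'_\eta/\Lambda_Y$ is compact.
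\end{prop}

\begin{proof}
Let $\sigma_d(\eta)$ be the part of the sum with $\dim Y\ge d$. We bound it for all $\eta$ by downward induction on $d$.

Since $X$ has no Euclidean factor, $X'=X$ and $\Lambda_X=\Gamma$. For $x\in X'_\eta$, the quotient map is at most $k(\eta)$--to--one on $B(x,1/2)$, and this ball has at least the Euclidean volume. The images of such balls around a separated set are disjoint. This bounds $\sigma_n(\eta)$.

Let $d<n$. Choose representatives $Y$ for the orbits of dimension greater than $d$. For each of them choose points $p\in Y'_{\eta/M}$ representing a maximal separated subset of $Y'_{\eta/M}/\Lambda_Y$. There are at most $\sigma_{d+1}(\eta/M)$ pairs $(Y,p)$.

Now choose a separated subset of $Z'_\eta/\Lambda_Z$ for one $Z$ in each orbit of dimension $d$, and represent its points by pairs $(Z,z)$. We may translate each pair by its own element of $\Gamma$: two pairs with the same $Z$ will still have their points at distance greater than $1$. Apply Lemma~\ref{lem:push} to each pair. After translating, we may assume that the resulting $Y$ is one of our representatives and that $d(y,p)\le1$ for one of the chosen points $p$.

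Fix $(Y,p)$ and count the pairs $(Z,z)$ assigned to it. We have $Z=\Min(\lambda)\times E_Y$ with $d_\lambda(p)\le3$, so Lemma~\ref{lem:thick} leaves at most $k(\eta/M)$ possibilities for $Z$. For each $Z$, the points $z=\rho_Z(y)$ form a separated subset of $\bar B(\rho_Z(p),1)$, so there are at most $C$ of them. Therefore
\[
\sigma_d(\eta)\le\sigma_{d+1}(\eta)+C\,k(\eta/M)\,\sigma_{d+1}(\eta/M),
\]
which completes the induction. Finally, $\nu_\eta(Y)<\infty$ implies that the closed set $Y'_\eta$ is covered by finitely many orbits of closed unit balls.
\end{proof}

\subsection{A Morse function on each stratum}

\begin{prop}\label{prop:morse}
For every $Y\in\cY$ we have $c_{\Lambda_Y}(\Omega_Y)\le C\,\nu_\eps(Y)$.
\end{prop}

Fix $Y$ and write $\Lambda=\Lambda_Y$ and $\Omega=\Omega_Y$. Let $\cN\subset Y'_\eps$ be the preimage of a maximal separated subset of $Y'_\eps/\Lambda$. Consider the following convex functions on $Y'$:
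\[
h_\lambda=d_\lambda-|\lambda|\quad(\lambda\in S_Y),\qquad
u_p=\frac\eps2\bigl(1+d(p,\cdot)^2\bigr)\quad(p\in\cN).
\]
They are permuted by $\Lambda$ and are smooth on $\Omega$. On a compact set, only finitely many of them take values below any given bound. Let $f$ be their pointwise minimum. It is continuous and invariant, and $\Omega=\{f>0\}$. Moreover $f\le\eps$, since some $u_p$ is at most $\eps$ at each point of $Y'_\eps$, and some $h_\lambda$ is less than $\eps$ at every other point. For $0<a\le\eps$, the set $\{f\ge a\}$ is closed in $Y'_a$, so it is cocompact by Proposition~\ref{prop:count}.

Call one of these functions \emph{active} at $y$ if its value there is $f(y)$. Call $y\in\Omega$ \emph{critical} if $0$ lies in the convex hull of the gradients of the active functions. If $h_\lambda$ is active at $y$, then $d_\lambda(y)\le(M+1)\eps$. By \eqref{eq:margulis} and Lemma~\ref{lem:gradient}, for every $y\in\Omega$,
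\begin{equation}\label{eq:halfspace}
0\notin\operatorname{conv}\{\nabla h_\lambda(y):h_\lambda\text{ is active at }y\}.
\end{equation}

\begin{claim}\label{claim:number}
There are at most $C\,\nu_\eps(Y)$ orbits of critical points.
\end{claim}

\begin{proof}
At a critical point $y$, some convex combination of the active functions has zero gradient. By \eqref{eq:halfspace} it involves some $u_p$, so it is strictly convex and $y$ is its unique minimum. Hence $y$ is the unique minimum point of the maximum of the functions active at $y$. In particular, a critical point is determined by its set of active functions.

Since $u_p(y)\le\eps$, we have $d(p,y)\le1$. Every active $h_\lambda$ then has $d_\lambda(p)\le3$, which leaves at most $k(\eps)$ choices of $\lambda$. Every active $u_{p'}$ has $p'\in\cN\cap\bar B(p,2)$. This set meets at most $C$ orbits by separation, and meets each in at most $k(\eps)$ points by Lemma~\ref{lem:thick}. So for each $p$ there are at most $C$ possible active sets. Finally, $\cN$ consists of at most $\nu_\eps(Y)$ orbits.
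\end{proof}

The set $\Omega$ is non-empty, being the complement of a locally finite union of proper submanifolds. So $f$ attains a positive maximum, and all points where it does so are critical. Let $t_1<\dots<t_s$ be the critical values. Put $B_i=\{f\ge t_i\}$, and let $B_i^*$ be $B_i$ with the critical points of value $t_i$ removed. Then $B_s^*=\emptyset$. Put also $t_0=0$ and $B_0^*=\Omega$.

\begin{claim}\label{claim:flow}
For $0\le i<s$, there is an equivariant deformation retraction of $B_i^*$ onto $B_{i+1}$.
\end{claim}

\begin{proof}
At a non-critical point there is a vector on which all active differentials exceed $1$. This condition is convex, and it persists nearby because active sets can only shrink. Averaging over stabilizers and using an invariant partition of unity, we obtain a smooth invariant vector field with this property on the non-critical part of $\Omega$. Along its trajectories $f$ increases at rate at least $1$.

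For $t_i<a<t<t_{i+1}$ the set $\{a\le f\le t\}$ is cocompact and has no critical points. So the trajectory of $y\in B_i^*$ reaches every level $t$ with $f(y)\le t<t_{i+1}$, at a unique point $\Phi(y,t)$. Put $\Phi(y,t)=y$ for $t\le f(y)$. Then $\Phi$ is continuous and equivariant on $B_i^*\times[t_i,t_{i+1})$.

We show that $\Phi(\cdot,t)$ converges uniformly as $t\to t_{i+1}$. Let $r>0$ be so small that distinct critical points are more than $4r$ apart; this is possible by Claim~\ref{claim:number}. By cocompactness, the vector field is bounded by some $b_r$ on the part of $\{f\ge t_{i+1}/2\}$ outside the open $r$--balls around the critical points. For small $\tau$, the part of a trajectory with $t_{i+1}-\tau\le f<t_{i+1}$ therefore has length at most $b_r\tau<r$ outside these balls. It meets at most one ball, so its diameter is at most $3r$. Since $r$ is arbitrarily small, $\Phi$ extends continuously to $t=t_{i+1}$. The extension is the required deformation.
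\end{proof}

\begin{claim}\label{claim:local}
Let $y$ be a critical point of value $t_i$, with stabilizer $G\le\Lambda$. Then $y$ has arbitrarily small $G$--invariant open neighbourhoods $U$ in $B_i$ with $c_G(U,U\setminus\{y\})\le C$.
\end{claim}

\begin{proof}
By \eqref{eq:halfspace} and averaging, there is a $G$--fixed vector $e\in T_yY'$ with $dh_\lambda(e)>0$ for all active $h_\lambda$. For a small $\kappa>0$, we use the equivariant chart
\[
v\longmapsto\exp_y(w),\qquad w=v+\kappa|v|^2e,
\]
near $0\in T_yY'$. Let $g_1,\dots,g_l$ be the active functions minus $t_i$, written in this chart, and let $\ell_j$ be their differentials at $0$. If $g_j$ comes from some $h_\lambda$, convexity gives
\[
g_j(v)\ge\ell_j(w)=\ell_j(v)+\kappa\ell_j(e)|v|^2,\qquad\text{with }\ell_j(e)>0.
\]
If it comes from some $u_p$, non-positive curvature gives $g_j(v)\ge\ell_j(w)+\frac\eps2|w|^2$. Choose $\kappa$ with $\kappa|\ell_j(e)|\le\eps/8$ for all $j$. Then there are $a,b>0$ such that near $0$,
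\begin{equation}\label{eq:quadratic}
\ell_j(v)+a|v|^2\le g_j(v)\le\ell_j(v)+b|v|^2\qquad\text{for all }j.
\end{equation}
The constants $a,b$, and $b',b''$ below, may depend on $y$. They affect only the size of $U$.

For small $r$, the set $U=\{v:|v|<r,\ g_j(v)\ge0\text{ for all }j\}$ is an open neighbourhood of $y$ in $B_i$. Consider the $G$--invariant polyhedral cone
\[
\cK=\{v:\ell_j(v)\ge0\text{ for all }j\}
\]
and the Euclidean nearest point projection $\pi$ onto it. By \eqref{eq:quadratic}, $U$ contains $\cK\cap\{|v|<r\}$. Hoffman's inequality \cite{Ho} says that $|v-\pi v|$ is at most a constant times $\max_j\max\{0,-\ell_j(v)\}$. For $v\in U$ we have $\ell_j(v)\ge-b|v|^2$, and so
\[
|v-\pi v|\le b'|v|^2 .
\]
Put $v_\tau=(1-\tau)v+\tau\pi v$ for $0\le\tau\le1$. If $r$ is small, then $|v|/2\le|v_\tau|\le|v|$. Since the second derivatives of $g_j$ are bounded near $0$, we also have
\begin{align*}
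g_j(v_\tau)&\ge(1-\tau)g_j(v)+\tau g_j(\pi v)-b''\tau|v-\pi v|^2\\
&\ge\tau\Bigl(\frac a4|v|^2-b''(b')^2|v|^4\Bigr)\ge0 .
\end{align*}
Thus $v_\tau$ deforms $U$ equivariantly onto $\cK\cap\{|v|<r\}$, keeping non-zero vectors non-zero. Hence $c_G(U,U\setminus0)=c_G(\cK,\cK\setminus0)$.

If $\cK$ is a linear subspace, apply Proposition~\ref{prop:bundle}(a). Otherwise, the invariant functional $\ell=\sum_j\ell_j$, which is non-negative on $\cK$, is positive somewhere on $\cK$. Averaging gives a $G$--fixed $v_*\in\cK$ with $\ell(v_*)>0$. The straight line homotopy to $v_*$ equivariantly contracts both $\cK$ and $\cK\setminus0$, so $c_G(\cK,\cK\setminus0)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:morse}]
Choose the neighbourhoods of Claim~\ref{claim:local} equivariantly and pairwise disjoint. Together with $B_i^*$ they cover $B_i$. By (C2) and (C3), $c_\Lambda(B_i,B_i^*)$ is at most $C$ times the number of critical orbits of value $t_i$. By Claim~\ref{claim:flow}, (C1) and Claim~\ref{claim:number},
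\[
c_\Lambda(\Omega)\le\sum_{i=1}^sc_\Lambda(B_i,B_i^*)\le C\,\nu_\eps(Y).\qedhere
\]
\end{proof}

\subsection{Summing over the strata}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The kernel of $\Gamma_Y\to\Lambda_Y$ preserves each fibre $\{y\}\times E_Y$ and contains $A_Y$. So it acts properly and cocompactly on $E_Y$. By \eqref{eq:stratum}, Lemma~\ref{lem:product} and Proposition~\ref{prop:morse},
\[
c_{\Gamma_Y}(Y^\circ)\le C\,\nu_\eps(Y).
\]

Let $X_d$ be the complement in $X$ of all members of $\cY$ of dimension less than $d$. These sets are open and invariant, and
\[
\emptyset=X_{n+1}\subset X_n\subset\dots\subset X_0=X.
\]
Since $\cY$ is locally finite and closed under non-empty intersections, the difference $\Sigma_d=X_d\setminus X_{d+1}$ is the disjoint union of the $Y^\circ$ with $\dim Y=d$. It is a properly embedded invariant submanifold of $X_d$. Identify an invariant tubular neighbourhood of it in $X_d$ with the normal bundle $\xi_d$. By (C2), Proposition~\ref{prop:bundle}(b) and (C3),
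\[
c_\Gamma(X_d,X_{d+1})\le c_\Gamma(\xi_d,\xi_d\setminus\Sigma_d)\le C\,c_\Gamma(\Sigma_d)
\le C\sum_{\substack{Y\in\cY/\Gamma\\ \dim Y=d}}\nu_\eps(Y).
\]
Sum over $d$ using (C1). Since $\eps$ depends only on $n$, Proposition~\ref{prop:count} gives
\[
c_\Gamma(X)\le C_n\Vol(X/\Gamma).
\]
This is the first assertion. A $\Gamma$--homotopy equivalence induces a homotopy equivalence of orbit spaces, and the orbit space of a $\Gamma$--CW complex has one cell for each orbit of cells. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
A finite subgroup $H\le\Gamma$ fixes a point of $X$, so it embeds in $O(n)$. Hence $BH$ can be taken to be a bundle over the Grassmannian $BO(n)$ with fibre $O(n)/H$. By Theorem~\ref{thm:finite} for $V=O(n)$, the fibre is homotopy equivalent to a complex with at most $C$ cells. The $j$--dimensional Schubert cells of $BO(n)$ correspond to partitions of $j$ into at most $n$ parts, so there are at most $(j+1)^{n-1}$ of them. Replacing the fibre by its model over one cell at a time gives a model of $BH$ with at most $C(j+1)^{n-1}$ cells in dimension $j$.

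Let $W$ be the complex given by Theorem~\ref{thm:main}. It is contractible, so $E\Gamma\times_\Gamma W$ is a $K(\Gamma,1)$. This space is built by attaching one piece $BH\times D^i$ for each equivariant cell $\Gamma/H\times D^i$ of $W$. Replacing each $BH$ by the model above gives the stated number of cells. The presentation is read off from the $2$--skeleton, and the homology bound from the cellular chain complex with coefficients in the given module.
\end{proof}

\end{document}
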